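\documentclass[10pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{microtype}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pos}{Pos}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Psef}{Psef}
\DeclareMathOperator{\Mov}{Mov}

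\title{Bigness of the index cone of a threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The index cone of a projective threefold is the connected component, containing the ample classes, of the set of divisor classes that have positive cube and satisfy the Hodge index theorem. We prove that every class in this cone is big and has volume at least its cube. The result holds for all $\Q$-factorial projective threefolds in every characteristic, and it extends the Riemann--Roch criterion for bigness from surfaces to threefolds. The proof rests on two further results: a divisor that lies in the positive cone of every surface is pseudoeffective, and every class in the interior of the movable cone of curves is the square of a big divisor class. We show that the index cone can contain classes that are not pseudoeffective in every dimension at least four. As applications, we find big classes from the cubic form alone, transfer bigness along symplectomorphisms, and construct surfaces with high multiplicity along a given curve.
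\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $D$ be a divisor on a smooth projective surface with an ample class $H$. If $D^2>0$ and $DH>0$, then Riemann--Roch and Serre duality show that $D$ is big and that $\vol(D)\ge D^2$. The hypothesis says that $D$ lies in the component of $\{D^2>0\}$ containing $H$. The intersection form therefore locates an open cone of big classes, whatever the nef cone may be. On a threefold the argument breaks down, because a positive Euler characteristic may come from $H^2$ instead of $H^0$. The literal analogue of the statement is false as well. For example, on the blowup of $\PP^3$ at a point, with hyperplane class $A$ and ex\-cep\-tion\-al divisor $E$, the set $\{D^3>0\}$ is a half-plane, and it contains the class $2E-A$, which is not pseudoeffective. The usual substitute is the inequality $\vol(A-B)\ge A^3-3A^2B$ of Siu and Trapani \cite{Siu,Trapani}, which applies to classes $A$ and $B$ already known to be nef.

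The need for a criterion that uses only the cubic form arises in Wilson's work on the boundedness of Calabi--Yau threefolds \cite{Wil21}. There the cubic form and the second Chern class are given, the nef cone is unknown, and one has to produce a big divisor from these data. Wilson works in the cone where the cubic form is positive and its Hessian has the signature prescribed by the Hodge index theorem \cite{Wil04,Wil21}. He obtains boundedness when the threefold contains no rigid non-movable surface and when its Picard number is two, using birational geometry specific to Calabi--Yau threefolds. This raises the question whether the component of this cone containing the ample classes always consists of big classes. We show that it does on every $\Q$-factorial projective threefold, with no assumption on the canonical class, the Picard number, or the surfaces it contains. We also show that the answer is negative in each higher dimension. We do not address the boundedness problem itself, which requires an upper bound for the volume as well.

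\subsection*{The index cone}
Let $X$ be a normal $\Q$-factorial projective threefold of Picard number $\rho$ over an algebraically closed field, and fix an ample Cartier divisor $H$. A class $D\in N^1(X)_\R$ defines the symmetric bilinear form $q_D(u,v)=Duv$ on $N^1(X)_\R$. The \emph{index cone} $\Ind(X)$ is the connected component of
\[
\bigl\{D\in N^1(X)_\R:\ D^3>0,\ q_D\text{ has signature }(1,\rho-1)\bigr\}
\]
that contains $H$. It contains every ample class, and so it does not depend on $H$.

\begin{theorem}[Bigness of the index cone]\label{intro:big}
Every class $D\in\Ind(X)$ is big and satisfies $\vol(D)\ge D^3$. Equivalently, these conclusions hold whenever neither of the polynomials
\[
t\longmapsto(D+tH)^3,\qquad t\longmapsto\det q_{D+tH}
\]
has a root in $[0,\infty)$.
\end{theorem}

In the example above, $\det q_D$ vanishes on the ray through $A$, and this wall separates $2E-A$ from the ample cone. Our proof does not bound $h^2(mD)$. We instead write $D$ as the sum of a pseudoeffective class and a class $M$ with $M^3\ge D^3$ to which the Riemann--Roch argument applies (Theorem~\ref{thm:big}).

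We use the fact that $\Ind(X)$ is convex. In the setting of Hodge--Lefschetz modules of any weight, Li and Zheng \cite[Proposition~3.11]{LZ} deduced the convexity of the components of the locus of polarizations from work of Kashiwara and Kawai \cite{KK}; see \cite[\S3.3]{Li} for the resulting cone on a smooth complex projective variety. For cubic forms there is a short direct argument, which we include (Proposition~\ref{prop:convex}).

\subsection*{Positivity on surfaces}
By a surface in $X$ we mean an integral closed subscheme of dimension two. Let $\Pos(X)$ be the set of classes $M\in N^1(X)_\R$ such that $M^2S\ge0$ and $MHS\ge0$ for every surface $S\subset X$. This is a closed convex cone containing the nef cone, and it is larger in general. Its definition imposes no condition on curves or on the sign of $M^3$.

\begin{theorem}[Surface criterion]\label{intro:surface}
Every class $M\in\Pos(X)$ is pseudoeffective and satisfies $0\le M^3\le\vol(M)$. The interior of $\Pos(X)$ is contained in $\Ind(X)$.
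\end{theorem}

The argument is modeled on Kleiman's proof that a nef divisor has nonnegative top self-intersection \cite{Kle66}. Along the ray $M+tH$, bigness gives control of $h^2$, and this control keeps the volume away from zero (Theorem~\ref{thm:surface}). The second assertion follows by applying the Hodge index theorem on all surfaces at once (Proposition~\ref{prop:inside}).

\subsection*{Square roots of movable curve classes}
Let $\Mov_1(X)\subset N_1(X)_\R$ be the dual of the pseudoeffective cone of divisors. For smooth complex varieties, it is the closed cone generated by movable curves, by Boucksom, Demailly, P\u aun, and Peternell \cite{BDPP}. The map $M\mapsto M^2$ embeds the ample cone in $\Mov_1(X)$, but it need not reach the whole interior; see Fu and Xiao \cite{FX} and Greb and Toma \cite{GT}. Lehmann and Xiao \cite{LX} showed that every interior class is a positive product $\langle L^2\rangle$ of a big class $L$, which is defined as a limit over birational models. On a threefold, the ordinary product on $X$ itself is enough.

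\begin{theorem}[Square roots]\label{intro:roots}
The map $M\mapsto M^2$ is a diffeomorphism from the interior of $\Pos(X)$ onto the interior of $\Mov_1(X)$. In particular, every class in the interior of $\Mov_1(X)$ is the square of a unique class in $\Ind(X)$, and this class is big.
\end{theorem}

We prove this by a continuity argument, in which Theorem~\ref{intro:surface} supplies both openness and properness (Theorem~\ref{thm:roots}). Since $M^2D>0$ for any two classes $M$ and $D$ in the convex cone $\Ind(X)$, Theorem~\ref{intro:big} then follows by duality.

\subsection*{Higher dimensions and applications}
The index cone is defined in dimension $n$ by means of $D^n$ and the form $(u,v)\mapsto D^{n-2}uv$. The restriction to $n\le3$ cannot be removed.

\begin{proposition}[Failure in higher dimensions]\label{intro:four}
For every $n\ge4$, there is a smooth complex projective variety of dimension $n$ whose index cone contains a class that is not pseudoeffective.
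\end{proposition}

The fourfold is obtained from a hypersurface of large degree in $\PP^5$ by blowing up a plane curve and then a determinantal surface that meets the curve once (Proposition~\ref{prop:four}).

In Section~\ref{sec:applications}, we give three consequences of Theorem~\ref{intro:big}.
\begin{enumerate}
\item \emph{Big classes from the cubic form.} An integral cubic form determines a finite list of classes, one of which is big on any threefold having this form (Corollary~\ref{cor:list}).
\item \emph{Symplectic transfer.} Algebraic classes that are nef for one K\"ahler structure remain pseudoeffective for any projective structure with the same symplectic form. For instance, a projective threefold symplectomorphic to a weak Fano threefold has big anticanonical class (Corollary~\ref{cor:transfer}).
\item \emph{Multiplicity along curves.} On a threefold of Picard number one, a curve of moderate genus lies with high multiplicity on surfaces of the degree predicted by Riemann--Roch, however unstable its normal bundle is (Corollary~\ref{cor:curve}).
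\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{Cubic forms}
Let $b$ be a symmetric bilinear form on a finite-dimensional real vector space, with exactly one positive eigenvalue, and let $b(m,m)>0$. Then $b$ is negative semidefinite on $m^\perp$, and it is negative definite there if $b$ is nondegenerate. In particular, two vectors of positive square are never orthogonal. The set
\[
\{u:\ b(u,u)\ge0,\ b(u,m)\ge0\}
\]
is a closed convex cone, and any two of its elements pair nonnegatively. To see this, normalize $b(m,m)=1$ and write $u=sm+w$ with $w\in m^\perp$. The condition becomes $s\ge\|w\|$ for the seminorm $\|w\|=(-b(w,w))^{1/2}$, and the Cauchy--Schwarz inequality applies.

Now let $V$ be a real vector space of dimension $\rho$ with a symmetric trilinear form, written as a product. We regard a product $uv$ as an element of $V^*$, put $q_D(u,v)=Duv$, and let $\mathcal U\subset V$ be the open cone where $D^3>0$ and $q_D$ has signature $(1,\rho-1)$. On $\mathcal U$, set $\phi(D)=(D^3)^{1/3}$.

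\begin{proposition}\label{prop:convex}
Every connected component $\mathcal P$ of $\mathcal U$ is a convex cone on which $\phi$ is concave. For $A,B\in\mathcal P$, we have
\begin{equation}\label{eq:KT}
A^2B\ge\phi(A)^2\phi(B).
\end{equation}
The map $\mathcal P\to V^*$ sending $D$ to $D^2$ is a diffeomorphism onto an open set.
\end{proposition}

\begin{proof}
The differential of $\phi$ at $C\in\mathcal U$ is $v\mapsto C^2v/\phi(C)^2$, and its Hessian is
\[
v\longmapsto 2\phi(C)^{-5}\bigl(C^3\cdot Cv^2-(C^2v)^2\bigr).
\]
The Hessian is nonpositive because of the signature of $q_C$. Hence, if a segment $[A,B]$ lies in $\mathcal U$, then $\phi$ is concave on it. For $C=(1-s)A+sB$ with $0\le s\le1$, this gives
\begin{equation}\label{eq:segment}
\phi(C)\ge(1-s)\phi(A)+s\phi(B),\qquad C^2A\ge\phi(C)^2\phi(A),\qquad C^2B\ge\phi(C)^2\phi(B),
\end{equation}
where the last two inequalities say that $\phi$ lies below its tangent at $C$.

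Fix $A\in\mathcal P$. The set of $B\in\mathcal P$ with $[A,B]\subset\mathcal U$ is nonempty and open, and we claim that it is closed in $\mathcal P$. Let $B\in\mathcal P$ be a limit of such points, and let $C=(1-s)A+sB$ with $0<s<1$. Then \eqref{eq:segment} holds by continuity, so $C^3$, $C^2A$, and $C^2B$ are positive. The form $q_C$ has exactly one positive eigenvalue, since it is a limit of forms of signature $(1,\rho-1)$ and $q_C(C,C)>0$. Suppose that $v\ne0$ lies in its kernel. Then $q_A(C,v)=q_C(A,v)=0$, while $q_A(C,C)>0$. Since $q_A$ has signature $(1,\rho-1)$, we obtain $Av^2<0$. In the same way $Bv^2<0$, which contradicts $Cv^2=0$. Thus $C\in\mathcal U$, proving the claim. It follows that $\mathcal P$ is convex, and \eqref{eq:KT} is the case $s=0$ of \eqref{eq:segment}.

The differential of $D\mapsto D^2$ is $2q_D$, which is invertible. If $A^2=B^2$ with $A,B\in\mathcal P$, then $A-B$ lies in the kernel of $q_{A+B}$, so $A=B$.
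\end{proof}

\subsection{The Hodge index theorem}
From here to the end of Section~\ref{sec:big}, $X$ is a normal $\Q$-factorial projective threefold over an algebraically closed field, $H$ is an ample Cartier divisor, and $V=N^1(X)_\R$, so that $V^*=N_1(X)_\R$. We denote the interior of a cone by a superscript $\circ$.

For every surface $S\subset X$, the form $(u,v)\mapsto uvS$ on $V$ has exactly one positive eigenvalue, by the Hodge index theorem on a resolution of $S$. Taking for $S$ an integral member of $|mH|$ shows the same for $q_H$. Moreover, a Cartier divisor $L$ with $LH^2=L^2H=0$ is numerically trivial \cite[Theorem~9.6.3]{Kle05}. The kernel of $q_H$ is defined over $\Q$, so it vanishes. Hence $H\in\mathcal U$, and the component $\Ind(X)$ of $\mathcal U$ containing $H$ is well defined.

\subsection{Cones and volumes}
Let $\Psef(X)\subset V$ be the closed convex cone generated by effective divisors. Its interior is the cone of big classes. The volume of a Cartier divisor is $\vol(D)=\limsup_m 6h^0(X,mD)/m^3$. It extends to a continuous function on $V$, homogeneous of degree three, which is positive exactly on the big classes and does not decrease when a pseudoeffective class is added. We refer to \cite[\S2.2]{Laz} for these facts, and to \cite{Cut} for arbitrary characteristic.

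Put $\Mov_1(X)=\Psef(X)^*$. As $X$ is $\Q$-factorial, each surface has a nonzero class in $V$, and $\gamma\in V^*$ belongs to $\Mov_1(X)$ if and only if $\gamma S\ge0$ for all surfaces $S$. A class lies in $\Mov_1(X)^\circ$ if and only if it is positive on $\Psef(X)\setminus\{0\}$. Squares of ample classes lie in $\Mov_1(X)$, and they fill a neighborhood of $H^2$ by Proposition~\ref{prop:convex}. Therefore
\begin{equation}\label{eq:Hsquare}
H^2\in\Mov_1(X)^\circ.
\end{equation}

\section{Positivity on surfaces and the surface criterion}\label{sec:surface}

\subsection{Definition and statement of the criterion}

\begin{definition}\label{def:pos}
The cone $\Pos(X)$ consists of the classes $M\in V$ such that
\[
M^2S\ge0\quad\text{and}\quad MHS\ge0\qquad\text{for every surface }S\subset X.
\]
\end{definition}

By the Hodge index theorem, $\Pos(X)$ is an intersection of closed convex cones, and $MM'S\ge0$ for all $M,M'\in\Pos(X)$ and all surfaces $S$. It contains every ample class. Consequently, its interior consists exactly of the classes $M+tH$ with $M\in\Pos(X)$ and $t>0$.

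\begin{lemma}\label{lem:interior}
If $M\in\Pos(X)^\circ$, then $M^2\in\Mov_1(X)^\circ$, and both $M^2S$ and $MHS$ are positive for every surface $S$.
\end{lemma}

\begin{proof}
Write $M=M_0+tH$ with $M_0\in\Pos(X)$ and $t>0$. The classes $M_0^2$ and $M_0H$ lie in $\Mov_1(X)$. By \eqref{eq:Hsquare}, both $M^2=M_0^2+2tM_0H+t^2H^2$ and $MH=M_0H+tH^2$ lie in $\Mov_1(X)^\circ$.
\end{proof}

\begin{theorem}[Surface criterion]\label{thm:surface}
Every $M\in\Pos(X)^\circ$ is big and satisfies $0<M^3\le\vol(M)$. Consequently, every $M\in\Pos(X)$ is pseudoeffective and satisfies $0\le M^3\le\vol(M)$.
\end{theorem}

We first prove the volume bound for classes that are assumed to be big, and then remove that assumption.

\subsection{Second cohomology}
The following lemma replaces Serre vanishing in the classical proof of the Nakai--Moishezon criterion.

\begin{lemma}\label{lem:vanishing}
Let $L$ be a line bundle on $X$ such that $LHS>0$ for every surface $S$. If $\mathcal F$ is a coherent sheaf on $X$ whose support has dimension at most two, then $H^2(X,\mathcal F\otimes L^m)=0$ for $m\gg0$.
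\end{lemma}

\begin{proof}
The sheaf $\mathcal F$ has a finite filtration whose graded pieces are coherent sheaves on integral closed subschemes of dimension at most two. Pieces of dimension at most one have no $H^2$. A coherent sheaf on a surface $S$ is a quotient of a direct sum of sheaves $\OO_S(-rH)$, and $H^2(S,-)$ is right exact. We may therefore assume that $\mathcal F=\OO_S(-rH)$.

Let $\omega_S$ be the dualizing sheaf, so that $H^2(S,\mathcal G)^*\simeq\operatorname{Hom}(\mathcal G,\omega_S)$ for every coherent $\mathcal G$ \cite[Proposition~III.7.5]{Har}. Taking $\mathcal G$ to be the torsion subsheaf of $\omega_S$ shows that $\omega_S$ is torsion free. Hence it embeds in a direct sum of copies of $\OO_S(r'H)$ for some $r'$. If $H^2(S,L^m(-rH))\ne0$, then the line bundle $L^{-m}((r+r')H)|_S$ has a nonzero section. Since $S$ is integral, this forces
\[
(r+r')H^2S-m\,LHS\ge0,
\]
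which is false for large $m$.
\end{proof}

\begin{lemma}\label{lem:volume}
If $M\in\Pos(X)^\circ$ is big, then $\vol(M)\ge M^3$.
\end{lemma}

\begin{proof}
Both hypotheses are open conditions. By continuity and homogeneity, we may assume that $M$ is the class of an effective Cartier divisor $Z$. Lemmas~\ref{lem:interior} and~\ref{lem:vanishing} give $H^2(X,\OO_Z(mZ))=0$ for $m\gg0$. The exact sequence
\[
0\longrightarrow\OO_X((m-1)Z)\longrightarrow\OO_X(mZ)\longrightarrow\OO_Z(mZ)\longrightarrow0
\]
then shows that $h^2(X,mZ)$ is eventually nonincreasing, and hence bounded. By asymptotic Riemann--Roch,
\[
h^0(X,mZ)\ge\chi(X,mZ)-h^2(X,mZ)=\frac{M^3}{6}m^3+O(m^2).\qedhere
\]
\end{proof}

\subsection{Proof of the criterion}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
Let $M\in\Pos(X)^\circ$ and put $M_t=M+tH$, which lies in $\Pos(X)^\circ$ for all $t\ge0$. Suppose that $M$ is not big. Then there is $t_0\ge0$ such that $M_t$ is big for $t>t_0$, while $M_{t_0}$ is pseudoeffective and not big. By Lemma~\ref{lem:interior}, the class $M_{t_0}^2$ lies in $\Mov_1(X)^\circ$. In particular, $M_{t_0}\ne0$, and
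\[
M_{t_0}^3=M_{t_0}^2\cdot M_{t_0}>0.
\]
Applying Lemma~\ref{lem:volume} to $M_t$ and letting $t\downarrow t_0$, we obtain $\vol(M_{t_0})\ge M_{t_0}^3>0$, a contradiction. Thus $M$ is big. Now Lemma~\ref{lem:interior} gives $M^3>0$, and Lemma~\ref{lem:volume} gives $\vol(M)\ge M^3$. The assertion for $\Pos(X)$ follows by continuity.
\end{proof}

\begin{proposition}\label{prop:inside}
We have $\Pos(X)^\circ\subset\Ind(X)$. In particular, $\Ind(X)$ contains every ample class.
\end{proposition}

\begin{proof}
Let $M\in\Pos(X)^\circ$, and let $v$ lie in the kernel of $q_M$. For every surface $S$, we have $MvS=0$ and $M^2S>0$, so $v^2S\le0$ by the Hodge index theorem on $S$. This says that $-v^2\in\Mov_1(X)$. The functional $-v^2$ vanishes at $M$, which is an interior point of $\Psef(X)$ by Theorem~\ref{thm:surface}. Hence $v^2=0$ in $V^*$. We now have
\[
q_H(v,v)=0,\qquad q_H(M,v)=0,\qquad q_H(M,M)>0,
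\]
and the signature of $q_H$ forces $v=0$.

Thus $q_M$ is nondegenerate on the convex set $\Pos(X)^\circ$, which contains $H$, and so its signature is $(1,\rho-1)$ throughout. Since $M^3>0$ on this set, it lies in $\Ind(X)$.
\end{proof}

\section{Square roots and bigness}\label{sec:big}

\subsection{Square roots of movable curve classes}

\begin{theorem}[Square roots]\label{thm:roots}
The map $M\mapsto M^2$ is a diffeomorphism from $\Pos(X)^\circ$ onto $\Mov_1(X)^\circ$. A class in $\Mov_1(X)^\circ$ has no other square root in $\Ind(X)$.
\end{theorem}

\begin{proof}
The map takes values in $\Mov_1(X)^\circ$ by Lemma~\ref{lem:interior}. By Propositions~\ref{prop:inside} and~\ref{prop:convex}, it is a diffeomorphism onto an open subset, and squaring is injective on all of $\Ind(X)$. Since $\Mov_1(X)^\circ$ is connected, it remains to show that the image is closed in it.

Let $M_k\in\Pos(X)^\circ$ be a sequence with $M_k^2\to\gamma\in\Mov_1(X)^\circ$, and fix a norm on $V$. There is $c>0$ such that $M_k^2N\ge c\|N\|$ for all $N\in\Psef(X)$ and all large $k$. By Theorem~\ref{thm:surface}, we may take $N=M_k$. Together with \eqref{eq:KT}, this yields
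\[
c\|M_k\|\le M_k^3\le(M_k^2H)^{3/2}(H^3)^{-1/2}.
\]
The right-hand side is bounded, so a subsequence converges to some $M\in\Pos(X)$ with $M^2=\gamma$.

To see that $M$ is an interior point, choose $\epsilon>0$ such that $(M-sH)^2\in\Mov_1(X)^\circ$ for $0\le s\le\epsilon$. Let $S$ be a surface. Then $(M-sH)^2S>0$ for these values of $s$, so $(M-sH)HS\ne0$ by the Hodge index theorem on $S$. This number is nonnegative at $s=0$, and therefore positive on $[0,\epsilon]$. Hence $M-\epsilon H\in\Pos(X)$ and $M\in\Pos(X)^\circ$.
\end{proof}

\subsection{Bigness of the index cone}
The last step is a convex duality argument, in the spirit of the polar transforms of \cite{LX}.

\begin{theorem}[Bigness of the index cone]\label{thm:big}
Every $D\in\Ind(X)$ can be written as
\[
D=M+N,\qquad M\in\Pos(X),\quad N\in\Psef(X),\quad M^3\ge D^3.
\]
In particular, $D$ is big and $\vol(D)\ge D^3$. Every class $D$ in the closure of $\Ind(X)$ is pseudoeffective and satisfies the same inequality.
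\end{theorem}

\begin{proof}
Rescale so that $D^3=1$, and set
\[
K=\{M\in\Pos(X):M^3\ge1\}+\Psef(X).
\]
The first summand is nonempty, closed, and convex, because $\phi$ is concave on the closure of $\Ind(X)$, which contains $\Pos(X)$. Both summands lie in $\Psef(X)$ by Theorem~\ref{thm:surface}, and the functional $H^2$ is proper on $\Psef(X)$ by \eqref{eq:Hsquare}. Hence $K$ is closed and convex.

Suppose that $D\notin K$. Then some $\gamma\in V^*$ satisfies
\begin{equation}\label{eq:separate}
\gamma D<\inf_{B\in K}\gamma B.
\end{equation}
As $\gamma$ is bounded below on $K$, it belongs to $\Mov_1(X)$. Adding a small positive multiple of $H^2$ to $\gamma$ does not decrease the infimum, so we may assume that $\gamma\in\Mov_1(X)^\circ$. By Theorem~\ref{thm:roots}, we have $\gamma=P^2$ for some $P\in\Pos(X)^\circ$, and after rescaling $\gamma$ we may assume that $P^3=1$. Then $P\in K$, and \eqref{eq:separate} gives $P^2D<1$. On the other hand, $P$ and $D$ both lie in $\Ind(X)$, so $P^2D\ge1$ by \eqref{eq:KT}. This contradiction shows that $D\in K$.

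For the resulting decomposition, Theorem~\ref{thm:surface} yields $\vol(D)\ge\vol(M)\ge M^3\ge D^3>0$. The last assertion follows by continuity.
\end{proof}

To complete the proof of Theorem~\ref{intro:big}, we compare its two formulations. If $D\in\Ind(X)$, then $D+tH\in\Ind(X)$ for all $t\ge0$ by convexity, so neither polynomial vanishes on $[0,\infty)$. Conversely, $D+tH\in\Ind(X)$ for $t\gg0$. If neither polynomial has a root in $[0,\infty)$, then the sign of the cube and the signature are constant along the ray, and $D\in\Ind(X)$.

\begin{remark}[The four cones]\label{rem:cones}
We have shown that
\[
\Nef(X)\subset\Pos(X)\subset\overline{\Ind(X)}\subset\Psef(X),
\]
and all three inclusions can be strict. Let $X$ be the bundle of rank-one quotients of $\OO\oplus\OO(1)^{\oplus2}$ on $\PP^1$, with tautological class $\xi$ and fiber class $f$. Then $\xi^3=2$ and $\xi^2f=1$. The nef cone is spanned by $f$ and $\xi$, and the pseudoeffective cone by $f$ and $\xi-f$. For $M=\xi-sf$, we have
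\[
M^2(\xi-f)=1-2s,\qquad M^3=2-3s,\qquad\det q_M=-1.
\]
Thus $M$ lies in the four cones for $s\le0$, $s\le1/2$, $s\le2/3$, and $s\le1$, respectively. The square roots in Theorem~\ref{thm:roots} with $0<s<1/2$ are not nef.
\end{remark}

\section{Failure in higher dimensions}\label{sec:four}
For a smooth projective variety $X$ of dimension $n\ge2$, let $\Ind(X)$ be the component, containing the ample cone, of the set where $D^n>0$ and $(u,v)\mapsto D^{n-2}uv$ has signature $(1,\rho-1)$. Given $D^n>0$, the signature condition says that the Hessian of $\log(D^n)$ is negative definite. Indeed, this Hessian takes the value $-ns^2+n(n-1)D^{n-2}w^2/D^n$ at $sD+w$ when $D^{n-1}w=0$.

\subsection{Construction}
We work over $\C$. Let $Y\subset\PP^5$ be a smooth hypersurface of degree $k$, with hyperplane class $A$. By the Lefschetz hyperplane theorem, $Y$ has Picard number one. A general $3\times4$ matrix $\varphi$ of linear forms has rank at least two everywhere on $Y$. It has rank two along a smooth surface $\Sigma\subset Y$, which is connected by \cite{FL}. The blowup of $Y$ along $\Sigma$ is
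\[
Y'=\{(y,[z])\in Y\times\PP^3:\varphi(y)z=0\},
\]
a complete intersection of three divisors of bidegree $(1,1)$. If $E'$ is the exceptional divisor, then $F=3A-E'$ is the pullback of the hyperplane class of $\PP^3$. The numbers $A^{4-i}F^i$ for $0\le i\le4$ are $k,3k,3k,k,0$, and hence
\begin{equation}\label{eq:g}
(xA+aF)^4=k\,g(x,a),\qquad g(x,a)=x^4+12x^3a+18x^2a^2+4xa^3.
\end{equation}

Let $\Gamma$ be the intersection of $Y$ with a general plane through a point $o\in\Sigma$. It is a smooth connected curve of degree $k$ that meets $\Sigma$ only at $o$, and it is not tangent to $\Sigma$ there. Let $X_1$ be the blowup of $Y$ along $\Gamma$, with exceptional divisor $G$. Let $X$ be the blowup of $X_1$ along the strict transform $\widetilde\Sigma$ of $\Sigma$, with exceptional divisor $E$. Suppressing pullbacks, the classes $A,G,E$ form a basis of $N^1(X)_\R$.

\begin{lemma}\label{lem:quartic}
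For $D=(x+3a)A-aE-bG$, we have
\begin{equation}\label{eq:quartic}
D^4=k\,g(x,a)-4k(x+3a)b^3+3kb^4+a^4-4a^3b+6a^2b^2.
\end{equation}
\end{lemma}

\begin{proof}
Put $t=x+3a$ and $L=tA-bG$. On $X_1$, we have $A^2G=0$ and $(A-G)^3=0$, since $A-G$ defines a morphism to $\PP^2$. This gives $L^4=k(t^4-4tb^3+3b^4)$.

For the blowup of a smooth fourfold along a smooth surface $T$ with normal bundle $N$, the standard formula reads
\begin{equation}\label{eq:blowup}
(L-aE)^4=L^4-6a^2\int_TL^2+4a^3\int_TL\,c_1(N)-a^4\int_T\bigl(c_1(N)^2-c_2(N)\bigr).
\end{equation}
The map $\pi\colon\widetilde\Sigma\to\Sigma$ is the blowup at $o$, and $G$ restricts to its exceptional curve $e$. Choose local coordinates at $o$ with $\Sigma=\{z_1=z_2=0\}$ and $\Gamma=\{z_2=z_3=z_4=0\}$. In the chart where $z_3$ defines $G$, the surface $\widetilde\Sigma$ is cut out by $z_1$ and $z_2/z_3$, and similarly for $z_4$. The normal bundles $N$ of $\Sigma$ and $\widetilde N$ of $\widetilde\Sigma$ therefore fit into an exact sequence
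\[
0\longrightarrow\widetilde N\longrightarrow\pi^*N\longrightarrow\OO_e\longrightarrow0.
\]
Thus $c_1(\widetilde N)=\pi^*c_1(N)-e$ and $c_2(\widetilde N)=\pi^*c_2(N)$. On passing from $(\Sigma,tA)$ to $(\widetilde\Sigma,L)$, the three integrals in \eqref{eq:blowup} decrease by $b^2$, $b$, and $1$, respectively. Comparing with $(tA-aE')^4=k\,g(x,a)$ proves \eqref{eq:quartic}.
\end{proof}

\subsection{A segment leaving the pseudoeffective cone}

\begin{proposition}\label{prop:four}
For $k$ sufficiently large, $\Ind(X)$ contains a class that is not pseudoeffective. The same holds for $X\times\PP^{n-4}$ for every $n>4$.
\end{proposition}

\begin{proof}
Consider the classes
\[
D_a=3A-\tfrac1kG-aE,
\]
which correspond to $x=3-3a$ and $b=1/k$. The class $3A-\frac1kG$ is ample on $X_1\subset Y\times\PP^2$, so $D_a$ is ample on $X$ for small $a>0$. We claim that, for large $k$, the class $D_a$ satisfies the two defining conditions of the index cone for all $0\le a\le1$.

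On this interval, \eqref{eq:quartic} gives $D_a^4\ge x^4+a^4-O(1/k)$, which is positive for large $k$. Let $Q$ be $1/12$ times the Hessian of \eqref{eq:quartic} in the variables $(x,a,b)$, so that $Q$ represents the form $D^2uv$. Its upper-left $2\times2$ block is $kQ_g+\operatorname{diag}(0,(a-b)^2)$, where
\[
Q_g=\begin{pmatrix}x^2+6xa+3a^2&3x^2+6xa+a^2\\3x^2+6xa+a^2&3x^2+2xa\end{pmatrix},
\]
and its remaining entries are
\[
Q_{xb}=-kb^2,\qquad Q_{ab}=-3kb^2+2ab-a^2,\qquad Q_{bb}=-2k(x+3a)b+3kb^2+a^2.
\]
Evaluate at $D_a$ and multiply on both sides by $\operatorname{diag}(k^{-1/2},k^{-1/2},1)$. As $k\to\infty$, the result converges to $Q_g\oplus(a^2-6)$, uniformly in $a\in[0,1]$. Since
\[
\det Q_g=-(6x^4+16x^3a+21x^2a^2+6xa^3+a^4)<0,
\]
the limit has signature $(1,2)$. This proves the claim. As $\Ind(X)$ is open, it contains $D_a$ for some $a>1$.

A general fiber of $Y'\to\PP^3$ misses the preimage of $\Gamma$, which is a curve. Such fibers therefore form a covering family of curves $C$ on $X$, with $AC=k$, $EC=3k$, and $GC=0$. For $a>1$, we obtain $D_aC=3k(1-a)<0$, so $D_a$ is not pseudoeffective.

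Finally, let $h$ be the hyperplane class of $\PP^{n-4}$. Up to a constant, $\log((D+sh)^n)$ equals $\log(D^4)+(n-4)\log s$, so $\Ind(X)+\R_{>0}h\subset\Ind(X\times\PP^{n-4})$. The class $D_a+h$ is negative on the covering family formed by the curves $C\times\{\mathrm{pt}\}$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Big classes from the cubic form}
A cubic form does not always determine which component of $\mathcal U$ contains the ample cone, but it leaves only finitely many choices.

\begin{corollary}\label{cor:list}
Let $\Lambda$ be a lattice with an integral symmetric trilinear form. There is a finite set $\Phi\subset\Lambda$ with the following property. For every normal $\Q$-factorial projective threefold $X$, and every isomorphism from $\Lambda$ to the group of numerical classes of Cartier divisors on $X$ that preserves the trilinear forms, some element of $\Phi$ is a big class of volume at least one.
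\end{corollary}

\begin{proof}
The semialgebraic set $\mathcal U\subset\Lambda_\R$ has finitely many components. Each is an open cone, so we may choose a lattice point in each. One of these points lies in $\Ind(X)$, and its cube is a positive integer. Now apply Theorem~\ref{thm:big}.
\end{proof}

For smooth complex threefolds with $h^{2,0}=0$, such as Calabi--Yau threefolds, one can take $\Lambda$ to be $H^2(X,\mathbb Z)$ modulo torsion. The set $\Phi$ then depends only on the oriented homotopy type.

\subsection{Transfer along symplectomorphisms}

\begin{corollary}\label{cor:transfer}
Let $X$ be a smooth complex projective threefold and $X'$ a compact K\"ahler threefold. Let $\psi\colon H^2(X',\R)\to H^2(X,\R)$ be an isomorphism that preserves the cubic forms and sends some K\"ahler class to a K\"ahler class. If $\alpha'$ is a nef class on $X'$ such that $\alpha=\psi(\alpha')$ lies in $N^1(X)_\R$, then $\alpha$ is pseudoeffective and $\vol(\alpha)\ge\alpha'^{\,3}$.

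In particular, if $X$ and $X'$ are symplectomorphic for some choice of K\"ahler forms and $-K_{X'}$ is nef and big, then $-K_X$ is big and $\vol(-K_X)\ge(-K_{X'})^3$.
\end{corollary}

\begin{proof}
Let $\omega=\psi(\omega')$, where $\omega$ and $\omega'$ are K\"ahler classes. For $t\ge0$, the class $\omega'+t\alpha'$ is K\"ahler. Hence $\omega+t\alpha$ has positive cube, and $q_{\omega+t\alpha}$ is nondegenerate on $H^2(X,\R)$ by hard Lefschetz on $X'$. Since $\omega+t\alpha$ has type $(1,1)$, the subspaces $H^{1,1}$ and $H^{2,0}\oplus H^{0,2}$ are orthogonal for this form, so it is nondegenerate on $H^{1,1}(X,\R)$.

Apply Proposition~\ref{prop:convex} to the cubic form on $H^{1,1}(X,\R)$, and let $\mathcal P$ be the component containing the K\"ahler cone. We have just shown that $\omega+t\alpha\in\mathcal P$ for all $t\ge0$, so $\alpha\in\overline{\mathcal P}$. By convexity, $H+t\alpha\in\mathcal P$ for an ample class $H$ and all $t\ge0$. The subspace $N^1(X)_\R$ contains the vector $H+t\alpha$, which has positive square for $q_{H+t\alpha}$. The restriction of this form to $N^1(X)_\R$ therefore has signature $(1,\rho-1)$. It follows that $H+t\alpha\in\Ind(X)$ for all $t\ge0$, so $\alpha\in\overline{\Ind(X)}$, and Theorem~\ref{thm:big} applies. For the last assertion, note that a symplectomorphism preserves the orientation and the first Chern class.
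\end{proof}

\subsection{Multiplicity along a curve}
Let $Y$ be a smooth projective threefold of Picard number one with an ample class $A$, and let $C\subset Y$ be a smooth connected curve of genus $g$. Put
\[
h=A^3,\qquad d=AC,\qquad\nu=\deg N_{C/Y}=2g-2-K_YC.
\]
Let $X$ be the blowup of $Y$ along $C$, with exceptional divisor $E$. For rational $t$, bigness of $tA-E$ implies that, for large divisible $m$, some divisor in $|mtA|$ has multiplicity at least $m$ along $C$.

\begin{corollary}\label{cor:curve}
Suppose that $\nu<2\sqrt{d^3/h}$, and let $\tau$ be the largest real root of $ht^3-3dt+\nu$. Then $tA-E$ is big for every $t>\tau$, and
\[
\vol(tA-E)\ge ht^3-3dt+\nu.
\]
\end{corollary}

\begin{proof}
We have $A^2E=0$, $AE^2=-d$, and $E^3=-\nu$. In the basis $A,E$, this gives
\[
(tA-E)^3=ht^3-3dt+\nu,\qquad
\det q_{tA-E}=\det\begin{pmatrix}ht&d\\d&\nu-dt\end{pmatrix}=-(hdt^2-h\nu t+d^2).
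\]
The hypothesis says that the cubic is negative at $t=\sqrt{d/h}$, so $\tau>0$. It also implies that the determinant is negative for every $t>0$, because $hdt^2+d^2\ge2t\sqrt{hd^3}$. Hence the ray $\{tA-E:t>\tau\}$ lies in $\mathcal U$. This ray contains ample classes, so it lies in $\Ind(X)$, and Theorem~\ref{thm:big} applies.
\end{proof}

For disjoint unions of lines in $\PP^3$, a bound by the largest root of the corresponding cubic is due to Dumnicki, Harbourne, Szemberg, and Tutaj-Gasi\'nska \cite{DHST}, who count the imposed conditions directly. Corollary~\ref{cor:curve} uses no information about $N_{C/Y}$ beyond its degree.

\begin{thebibliography}{DHST14}

\bibitem[BDPP13]{BDPP}
S. Boucksom, J.-P. Demailly, M. P\u aun, and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), no.~2, 201--248.

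\bibitem[Cut15]{Cut}
S. D. Cutkosky, \emph{Teissier's problem on inequalities of nef divisors}, J. Algebra Appl. \textbf{14} (2015), no.~9, Paper No.~1540002.

\bibitem[DHST14]{DHST}
M. Dumnicki, B. Harbourne, T. Szemberg, and H. Tutaj-Gasi\'nska, \emph{Linear subspaces, symbolic powers and Nagata type conjectures}, Adv. Math. \textbf{252} (2014), 471--491.

\bibitem[FX14]{FX}
J. Fu and J. Xiao, \emph{Relations between the K\"ahler cone and the balanced cone of a K\"ahler manifold}, Adv. Math. \textbf{263} (2014), 230--252.

\bibitem[FL81]{FL}
W. Fulton and R. Lazarsfeld, \emph{On the connectedness of degeneracy loci and special divisors}, Acta Math. \textbf{146} (1981), 271--283.

\bibitem[GT17]{GT}
D. Greb and M. Toma, \emph{Compact moduli spaces for slope-semistable sheaves}, Algebr. Geom. \textbf{4} (2017), no.~1, 40--78.

\bibitem[Har77]{Har}
R. Hartshorne, \emph{Algebraic geometry}, Graduate Texts in Mathematics, vol.~52, Springer-Verlag, New York, 1977.

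\bibitem[KK87]{KK}
M. Kashiwara and T. Kawai, \emph{The Poincar\'e lemma for variations of polarized Hodge structure}, Publ. Res. Inst. Math. Sci. \textbf{23} (1987), no.~2, 345--407.

\bibitem[Kle66]{Kle66}
S. L. Kleiman, \emph{Toward a numerical theory of ampleness}, Ann. of Math. (2) \textbf{84} (1966), 293--344.

\bibitem[Kle05]{Kle05}
\bysame, \emph{The Picard scheme}, Fundamental algebraic geometry, Math. Surveys Monogr., vol.~123, Amer. Math. Soc., Providence, RI, 2005, pp.~235--321.

\bibitem[Laz04]{Laz}
R. Lazarsfeld, \emph{Positivity in algebraic geometry. I}, Ergebnisse der Mathematik und ihrer Grenzgebiete (3), vol.~48, Springer-Verlag, Berlin, 2004.

\bibitem[LX19]{LX}
B. Lehmann and J. Xiao, \emph{Positivity functions for curves on algebraic varieties}, Algebra Number Theory \textbf{13} (2019), no.~6, 1243--1279.

\bibitem[Li26]{Li}
E. Li, \emph{Schubert positivity for filtered bundles} (2026). [arXiv:2611.31862].

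\bibitem[LZ26]{LZ}
E. Li and W. Zheng, \emph{Hodge--Riemann relations for nef bundles} (2026). [arXiv:2610.37650].

\bibitem[Siu93]{Siu}
Y.-T. Siu, \emph{An effective Matsusaka big theorem}, Ann. Inst. Fourier (Grenoble) \textbf{43} (1993), no.~5, 1387--1405.

\bibitem[Tra95]{Trapani}
S. Trapani, \emph{Numerical criteria for the positivity of the difference of ample divisors}, Math. Z. \textbf{219} (1995), no.~3, 387--401.

\bibitem[Wil04]{Wil04}
P. M. H. Wilson, \emph{Sectional curvatures of K\"ahler moduli}, Math. Ann. \textbf{330} (2004), no.~4, 631--664.

\bibitem[Wil21]{Wil21}
\bysame, \emph{Boundedness questions for Calabi--Yau threefolds}, J. Algebraic Geom. \textbf{30} (2021), no.~4, 631--684.

\end{thebibliography}
\end{document}
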